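\documentclass[12pt,leqno]{amsart}
\usepackage{amsmath,amssymb}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{claim}[theorem]{Claim}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\newtheorem{remarks}[theorem]{Remarks}

\newcommand{\ZZ}{\mathbb{Z}}
\newcommand{\QQ}{\mathbb{Q}}
\newcommand{\RR}{\mathbb{R}}
\newcommand{\CC}{\mathbb{C}}
\DeclareMathOperator{\Ad}{Ad}
\DeclareMathOperator{\tr}{tr}
\DeclareMathOperator{\Gal}{Gal}
\DeclareMathOperator{\Lie}{Lie}
\DeclareMathOperator{\End}{End}
\DeclareMathOperator{\Spec}{Spec}

\begin{document}

\title[Weakly commensurable subgroups]{Finiteness of algebraic groups having weakly commensurable dense subgroups}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
Chernousov, Rapinchuk and Rapinchuk conjectured that the finitely generated Zariski-dense subgroups which are weakly commensurable to a given one lie in finitely many simple algebraic groups over their common trace field. We prove this for all types and all trace fields up to the adjunction of roots of unity. We prove it as stated for the subgroups of a large class of real simple groups. This class contains the compact groups, the non-quasi-split groups of types $A$, $D$, $E$, and the isometry groups of the real hyperbolic spaces of dimension at least $5$.
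\end{abstract}

\maketitle

\section{Introduction}

Let $F$ be a field of characteristic zero. For $i=1,2$, let $G_i$ be an absolutely simple adjoint $F$--group and $\Gamma_i\subset G_i(F)$ a finitely generated Zariski-dense subgroup. Eigenvalues and traces always refer to the adjoint representation. Following Prasad-Rapinchuk \cite{PR2}, two semisimple elements are \emph{weakly commensurable} if the subgroups of $\overline F^\times$ generated by their eigenvalues meet non-trivially. The groups $\Gamma_1$ and $\Gamma_2$ are weakly commensurable if each semisimple element of infinite order of either group is weakly commensurable to such an element of the other. This is the counterpart for subgroups of having the same maximal tori up to isogeny. It arose from the study of lengths of closed geodesics.

The traces of $\Gamma_i$ generate a finitely generated field, the \emph{trace field}. By Vinberg \cite{V}, $G_i$ has a canonical form $H_i$ over this field whose rational points contain $\Gamma_i$; it is the \emph{hull} of $\Gamma_i$. Weakly commensurable subgroups have the same trace field $K$, and their hulls have the same type, up to the exchange of $B_n$ and $C_n$ \cite[th.~1 and 2]{PR2}. The remaining question is that of the $K$--form. The eigenvalue rigidity conjecture \cite[conj.~6.1]{CRR1}, \cite[conj.~6.1]{Ra} predicts that
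\begin{quote}
\emph{for a fixed $\Gamma_1$, the hulls of the groups $\Gamma_2$ weakly commensurable to $\Gamma_1$ fall into finitely many $K$--isomorphism classes.}
\end{quote}

Finite generation cannot be dropped. Beli-Gille-Lee \cite{BGL} constructed, over a very large field, infinitely many groups of type $G_2$ with coherently equivalent systems of maximal tori, and their groups of rational points are pairwise weakly commensurable.

Chernousov-Rapinchuk-Rapinchuk \cite[th.~1.8]{CRR3} reduced the conjecture to the finiteness of the set of forms with good reduction. This settles the case of number fields and that of inner forms of type $A$. In other types the finiteness of forms with good reduction is tied to open problems on unramified cohomology in degree $\geq 3$. It is known for certain families of groups over special fields, mainly function fields of curves over number fields \cite{CRR2,CRR3,Ri}.

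We go around this difficulty and obtain three results, with no restriction on the type or on the transcendence degree of $K$ (Theorem \ref{main}).

\smallskip
\noindent (1) The hulls always fall into finitely many isomorphism classes over the field obtained from $K$ by adjoining the roots of unity.

\smallskip
\noindent (2) The conjecture holds as stated if $G_1$ is a real group whose anisotropic kernel has roots of every length. In types $A$, $D$, $E$ this only means that $G_1$ is not quasi-split.

\smallskip
\noindent (3) The groups $\Gamma_2$ having the same eigenvalues as $\Gamma_1$ always have finitely many hulls over $K$.

\smallskip
Statement (2) applies to length-commensurable hyperbolic manifolds of dimension $\geq 5$ and possibly infinite volume (Corollary \ref{cor_hyp}); the case of Riemann surfaces is \cite[th.~1.9]{CRR3}. We do not prove the full conjecture, see Remarks \ref{rem_final}.

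The proof uses a single element $\gamma_1\in\Gamma_1$. Its centralizer embeds, up to isogeny, in every hull $H_2$, so that $H_2$ is described by a class in the Galois cohomology of a torus. Refining the study of reduction in \cite{CRR3}, we show that this class is unramified, except along the divisors where an eigenvalue of $\gamma_1$ becomes a root of unity. There are infinitely many such divisors. They are described in the appendix by means of the cyclotomic Hilbert irreducibility theorem of Dvornicich-Zannier.

\section{Weakly commensurable subgroups and maximal tori}

A \emph{pair} $(H,\Gamma)$ over a field $k$ consists of an absolutely simple adjoint $k$--group $H$ and a finitely generated Zariski-dense subgroup $\Gamma\subset H(k)$. By a \emph{coset} we mean a coset of a normal subgroup of finite index of $\Gamma$. Cosets are Zariski-dense.

\subsection{Generic elements}
A regular semisimple element $\gamma\in H(k)$ lies in a unique maximal torus $T$. It is \emph{$k$--generic} if the image of the absolute Galois group of $k$ in the automorphism group of $X^*(T)$ contains the Weyl group. If $k\subset\RR$, an element is \emph{$\RR$--regular} if it has the least possible number of eigenvalues of modulus $1$. The torus of a regular and $\RR$--regular element contains a maximal $\RR$--split torus.

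\begin{theorem}[Prasad, Prasad-Rapinchuk]\label{th_generic}
Let $(H,\Gamma)$ be a pair over a finitely generated field $k$.

\smallskip
\noindent (1) The group $\Gamma$ contains a $k$--generic element of infinite order.

\smallskip
\noindent (2) If $k$ has characteristic zero, some coset consists of $k$--generic elements.

\smallskip
\noindent (3) If $k\subset\RR$, every coset contains an $\RR$--regular element.
\end{theorem}

Assertions (1) and (2) are proved in \cite{PR3}; we shall use (1) in positive characteristic as well. For (3), a subgroup of finite index contains an $\RR$--regular element $h$ \cite{P}. For $g$ in a dense Zariski-open set, $gh^n$ is then $\RR$--regular for large $n$, see the proof of \cite[th.~2]{PR1}.

From now on $K$ is a finitely generated field of characteristic zero and $(H_1,\Gamma_1)$ is a pair over $K$. A \emph{partner} is a pair $(H_2,\Gamma_2)$ over $K$ such that $\Gamma_2$ is weakly commensurable to $\Gamma_1$. By \cite[th.~1]{PR2}, $H_1$ and $H_2$ then have the same rank, and their Weyl groups have the same order.

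For a semisimple element $\gamma$, let $V(\gamma)\subset \overline K^\times\otimes_\ZZ\QQ$ be the subspace spanned by its eigenvalues. If $T$ is a maximal $K$--torus containing $\gamma$, evaluation at $\gamma$ is a Galois-equivariant surjection $X^*(T)_\QQ\to V(\gamma)$. If $\gamma$ is $K$--generic of infinite order, this map is bijective, because its source is irreducible. The next lemma is a form of the isogeny theorem \cite[th.~4.2]{PR2}.

\begin{lemma}\label{lem_match}
Let $(H_2,\Gamma_2)$ be a partner. Let $\gamma_1\in\Gamma_1$ be $K$--generic of infinite order, and let $\gamma_2\in\Gamma_2$ be a semisimple element weakly commensurable to $\gamma_1$. Then $\gamma_2$ is regular, and the tori $T_i$ of the $\gamma_i$ satisfy
\[
X^*(T_1)_\QQ\cong V(\gamma_1)=V(\gamma_2)\cong X^*(T_2)_\QQ .
\]
The same holds with the indices exchanged.
\end{lemma}

\begin{proof}
No non-zero character of $T_1$ takes a root of unity as its value at $\gamma_1$. Hence $V(\gamma_1)\cap V(\gamma_2)\neq 0$, and $V(\gamma_1)\subset V(\gamma_2)$ by irreducibility. Since the ranks agree, equality holds and evaluation at $\gamma_2$ is injective. In particular no root is trivial on $\gamma_2$.
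\end{proof}

\begin{lemma}\label{lem_trace}
Let $(H,\Gamma)$ be a pair over $K$, and let $A\subset K$ be a subring containing the traces of a coset $g\Gamma'$. Then $\Ad\Gamma'$ is contained in a finitely generated $A$--submodule of $\End(\Lie H)$.
\end{lemma}

\begin{proof}
By Burnside's theorem there are $g_j\in g\Gamma'$ such that the $\Ad g_j$ form a basis of $\End(\Lie H)$. Let $(e_j)$ be the dual basis for the trace form. For $h\in\Gamma'$ we have $\Ad h=\sum_j \tr(\Ad g_jh)\,e_j$.
\end{proof}

\begin{lemma}\label{lem_bounded}
Let $(H_2,\Gamma_2)$ be a partner.

\smallskip
\noindent (1) If $\Gamma_1$ is bounded for a discrete valuation $v$ of $K$, so is $\Gamma_2$.

\smallskip
\noindent (2) For every embedding $K\to\RR$, the groups $H_1$ and $H_2$ have the same real rank.
\end{lemma}

\begin{proof}
(1) Choose a coset of $K$--generic elements in $\Gamma_2$. The eigenvalues of its elements are integral at $v$. This is clear for elements of finite order, and follows from Lemma \ref{lem_match} for the others. We conclude by Lemma \ref{lem_trace}.

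\smallskip
\noindent (2) Suppose that $H_2$ has real rank $r>0$. By Theorem \ref{th_generic}, $\Gamma_2$ contains a $K$--generic $\RR$--regular element. It has infinite order and its torus has real rank $r$. By Lemma \ref{lem_match}, this torus is $K$--isogenous to a maximal torus of $H_1$. So $H_1$ has real rank at least $r$, and we conclude by symmetry.
\end{proof}

\subsection{A test element}

\begin{proposition}\label{prop_test}
Assume that some trace of $\Gamma_1$ is transcendental over $\QQ$. There is a $K$--generic element $\gamma_1\in\Gamma_1$, with torus $T_1$ and root system $\Phi_1\subset V=V(\gamma_1)$, having the following properties.

\smallskip
(i) For each $\alpha\in\Phi_1$, the element $\alpha(\gamma_1)$ is transcendental.

\smallskip
(ii) Let $(H_2,\Gamma_2)$ be any partner, and let $\gamma_2\in\Gamma_2$ be weakly commensurable to $\gamma_1$. Then the root systems $\Phi_1$ and $\Phi_2=\Phi(H_2,T_2)$ span the same lines in $V$. Up to a scalar, there are at most two possibilities for $\Phi_2\subset V$.

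\smallskip
\noindent If an embedding $K\to\RR$ is given, $\gamma_1$ can be chosen $\RR$--regular.
\end{proposition}

\begin{proof}
Let $L_0$ be the splitting field of the torus of some $K$--generic element of $\Gamma_1$ of infinite order. By Lemma \ref{lem_match}, $L_0$ splits $H_1$ and all its partners. Choose a coset of $L_0$--generic elements in $\Gamma_1$. It contains an element $g$ with transcendental trace $t$. Otherwise, by Lemma \ref{lem_trace} with $A=K\cap\overline\QQ$, a subgroup of finite index, and hence $\Gamma_1$, would have algebraic eigenvalues.

Choose a finitely generated ring $A\subset K$ containing the matrix entries of $\Ad\Gamma_1$, a derivation $\partial:A\to A$ with $\partial t\neq0$, and a maximal ideal $\mathfrak m$ not containing $\partial t$. If $g'\in\Gamma_1$ is congruent to $g$ modulo $\mathfrak m^2$, its trace is not killed by $\partial$, so is transcendental. As $A/\mathfrak m^2$ is finite, we get a coset of $L_0$--generic elements with transcendental trace. We take $\gamma_1$ in this coset, $\RR$--regular if required. The Galois submodule $V\cap(\overline\QQ^\times\otimes\QQ)$ of $V$ is proper, hence zero. This gives (i).

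The absolute Galois group of $L_0$ acts on $V$ through the whole of $W(\Phi_1)$, and also through a subgroup of $W(\Phi_2)$. These two groups have the same order, so they coincide. They have then the same reflections, hence the same root lines. If the root lines form one orbit, $\Phi_2$ is determined up to a scalar. Otherwise it is determined up to a scalar by saying which of the two orbits carries the long roots.
\end{proof}

\section{Fixed points in buildings}

Let $v$ be a discrete valuation of $K$, with completion $K_v$, ring of integers $\mathcal O_v$ and residue field $\kappa$. Let $E$ be the maximal unramified extension of $K_v$. For an adjoint $K_v$--group $H$ which splits over $E$, we consider the building of $H_E$ with its action of $\Gal(E/K_v)$; see \cite[\S 7]{BT1} and \cite[\S 5.1]{BT2}. For a point $y$ of the apartment of a split maximal torus $T$, let $W_y$ be the subgroup of the Weyl group generated by the reflections in the walls through $y$. The point $y$ is hyperspecial if and only if $W_y$ is the whole Weyl group. Since $H$ is adjoint, the hyperspecial points of the apartment form one orbit under $X_*(T)$.

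We begin with a variant of \cite[3.6.1]{T}. Congruences are modulo the maximal ideal of $E$.

\begin{lemma}\label{lem_fixed}
Let $T$ be a split maximal torus of $H_E$ with apartment $\mathcal A$, and let $\alpha$ be a root. Let $\gamma\in T(E)$ be a bounded element such that $\beta(\gamma)\not\equiv1$ for all roots $\beta\neq\pm\alpha$. Then every point $y$ fixed by $\gamma$ lies in $U_\alpha(E)\cdot\mathcal A$. If also $\alpha(\gamma)\not\equiv1$, then $y\in\mathcal A$.
\end{lemma}

\begin{proof}
Choose a positive system in which $\alpha$ is simple, with unipotent group $U$. Each orbit of $U(E)$ meets $\mathcal A$ exactly once. The stabilizer in $U(E)$ of a point $x\in\mathcal A$ is the product, in any order, of its intersections with the root groups. Let $U^h$ be generated by the $U_\beta$ with $\beta\neq\alpha$ of height $\geq h$. Then $U=U_\alpha\ltimes U^1$, and $U^h/U^{h+1}$ is central in $U/U^{h+1}$.

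Write $y=u_\alpha u\cdot x$ with $x\in\mathcal A$, $u_\alpha\in U_\alpha(E)$ and $u\in U^h(E)$. Modulo $U^{h+1}$, write $u=\prod x_\beta(t_\beta)$, where $\beta\neq\alpha$ runs over the roots of height $h$. As $\gamma$ fixes $x$ and $y$, the element $(u_\alpha u)^{-1}\gamma(u_\alpha u)\gamma^{-1}$ fixes $x$. Modulo $U^{h+1}$ it equals
\[
(u_\alpha^{-1}\gamma u_\alpha\gamma^{-1})\prod x_\beta\bigl((\beta(\gamma)-1)t_\beta\bigr).
\]
So each factor fixes $x$. Since $\beta(\gamma)-1$ is a unit, each $x_\beta(t_\beta)$ fixes $x$, and we can replace $u$ by an element of $U^{h+1}(E)$. By induction we reach $u=1$. If $\alpha(\gamma)\not\equiv 1$, the first factor shows in the same way that $u_\alpha$ fixes $x$.
\end{proof}

We say that $v$ is \emph{good} if $\kappa$ is finitely generated and if $H_1$ extends to a semisimple $\mathcal O_v$--group scheme $\mathcal H_1$ such that $\Gamma_1\subset\mathcal H_1(\mathcal O_v)$ has Zariski-dense image in the closed fibre. The next statement sharpens the good reduction theorem \cite[th.~1.8]{CRR3}, from which we borrow the use of generic tori: it locates the subgroup $\Gamma_2$ as well.

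\begin{proposition}\label{prop_hyper}
Let $v$ be good and let $(H_2,\Gamma_2)$ be a partner. Then $H_2$ splits over $E$, and some hyperspecial point of its building is fixed by both $\Gamma_2$ and $\Gal(E/K_v)$.
\end{proposition}

\begin{proof}
Let $K'\subset E$ be a finite extension of $K_v$, with residue field $\kappa'$. By Theorem \ref{th_generic}.(1), there is $\delta_1\in\Gamma_1$ whose reduction is $\kappa'$--generic of infinite order. Being a regular section, $\delta_1$ lies in a maximal torus of $\mathcal H_1$. So its torus $S_1$ splits over $E$, and $\delta_1$ is $K'$--generic. Moreover the reduction of $\chi(\delta_1)$ is not a root of unity for any non-zero character $\chi$ of $S_1$. Lemma \ref{lem_match} then provides $\delta_2\in\Gamma_2$, with torus $S_2$, such that:

\smallskip
(a) $S_2$ splits over $E$;

(b) $\Gal(E/K')$ acts on $X^*(S_2)$ through a group of order at least $|W|$, where $W$ is the Weyl group of $H_2$;

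(c) $\beta(\delta_2)\not\equiv1$ for every root $\beta$.

\smallskip
By (a), $H_2$ splits over $E$. The group $\Gamma_2$ is bounded by Lemma \ref{lem_bounded}. By the Bruhat-Tits fixed point theorem, $\Gamma_2\times\Gal(E/K_v)$ fixes a point $y$.

We now take for $K'$ a field which splits $H_2$, and choose $\delta_2$ accordingly. The point $y$ lies in the apartment of a $K'$--split maximal torus $S_0$. By (c) and Lemma \ref{lem_fixed}, it lies also in the apartment of $S_2$. Hence $S_2=gS_0g^{-1}$ for some $g$ in the parahoric subgroup of $H_2(E)$ attached to $y$. For $\sigma\in\Gal(E/K')$, the element $g^{-1}\sigma(g)$ belongs to this parahoric subgroup and normalizes $S_0$, so its image in $W$ lies in $W_y$. These images give the Galois action on $X^*(S_2)$. By (b) we get $W_y=W$.
\end{proof}

\begin{proposition}\label{prop_apart}
Keep the setting of Proposition \ref{prop_hyper}. Let $T_2$ be a maximal $K_v$--torus of $H_2$ split by $E$, with apartment $\mathcal A$, and let $\gamma_2\in\Gamma_2\cap T_2(K_v)$.

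\smallskip
\noindent (1) If $\beta(\gamma_2)\not\equiv1$ for all roots $\beta$, then $\Gal(E/K_v)$ fixes a hyperspecial point of $\mathcal A$.

\smallskip
\noindent (2) Assume that $\beta(\gamma_2)\not\equiv 1$ for all roots outside a Galois-stable pair $\{\pm\alpha\}$. Then the stabilizer of $\alpha$ in $\Gal(E/K_v)$ fixes a hyperspecial point of $\mathcal A$. So does the whole Galois group if the subgroup $H_{2,\alpha}$ generated by $U_{\pm\alpha}$ is anisotropic over $K_v$.
\end{proposition}

\begin{proof}
Let $y$ be the point given by Proposition \ref{prop_hyper}. In case (1), Lemma \ref{lem_fixed} gives $y\in\mathcal A$. In case (2), it gives $y=u\cdot x$ with $u\in U_\alpha(E)$ and $x\in\mathcal A$. The point $x$ is hyperspecial and is uniquely determined by $y$, so it is fixed by the stabilizer of $\alpha$.

The set $H_{2,\alpha}(E)\cdot\mathcal A$ projects equivariantly onto the tree of $H_{2,\alpha}$, and $\mathcal A$ is the full preimage of a line. The Galois group fixes a point of this line, and it fixes the image of $y$. If $H_{2,\alpha}$ is anisotropic, there is only one Galois-fixed point in the tree \cite[\S 5.1]{BT2}. Thus $y\in\mathcal A$ in that case.
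\end{proof}

\section{Applications to hulls}

\begin{definition}
An absolutely simple real group $G$ satisfies \emph{condition} (R) if every root of $G$ is conjugate under the absolute Weyl group to a root of the anisotropic kernel of $G$.
\end{definition}

In other words, the Satake diagram has a black node of each length. This holds for the compact groups, and for the groups with Lie algebra
\begin{gather*}
\mathfrak{su}(p,q)\ (p-q\geq2),\quad \mathfrak{so}(p,q)\ (p-q\geq4),\quad \mathfrak{sp}(p,q)\ (p\neq q),\\
\mathfrak{sl}_n(\mathbb H),\quad \mathfrak{so}^*(2n),\quad
\mathfrak e_{6(-14)},\ \mathfrak e_{6(-26)},\ \mathfrak e_{7(-5)},\ \mathfrak e_{7(-25)},\ \mathfrak e_{8(-24)},\ \mathfrak f_{4(-20)}.
\end{gather*}

We write $\mu$ for the group of all roots of unity, and $k^c=k(\mu)$ for a field $k$ of characteristic zero. Two subgroups \emph{have the same eigenvalues} if the sets of all eigenvalues of their semisimple elements are equal. They are then weakly commensurable.

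\begin{theorem}\label{main}
Let $\Gamma_1$ be a finitely generated Zariski-dense subgroup of an absolutely simple adjoint group in characteristic zero, with trace field $K$ and hull $H_1$. Let $\mathcal F$ be the set of $K$--isomorphism classes of the hulls of all such groups $\Gamma_2$ which are weakly commensurable to $\Gamma_1$.

\smallskip
\noindent (1) The members of $\mathcal F$ fall into finitely many isomorphism classes over $K^c$.

\smallskip
\noindent (2) If $H_1\times_K\RR$ satisfies {\rm (R)} for some embedding $\iota:K\to\RR$, then $\mathcal F$ is finite.

\smallskip
\noindent (3) In all cases, the hulls of the groups $\Gamma_2$ having the same eigenvalues as $\Gamma_1$ form a finite subset of $\mathcal F$.
\end{theorem}

\begin{proof}
If $K$ is a number field, $\mathcal F$ is finite by \cite[th.~1.8]{CRR3} and \cite[prop.~5.2]{RR1}. We assume that it is not. By \cite[th.~2]{PR2}, each $\Gamma_2$ has trace field $K$, so it defines a partner $(H_2,\Gamma_2)$. We fix $\gamma_1$ as in Proposition \ref{prop_test}; in case (2) we take it $\RR$--regular for $\iota$. For each partner we choose $\gamma_2\in\Gamma_2$ weakly commensurable to $\gamma_1$. In case (3) we choose it so that $\alpha(\gamma_1)$ is an eigenvalue of $\gamma_2$ for some $\alpha\in\Phi_1$.

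\medskip
\noindent\emph{The cocycle.} Let $L_1$ be the splitting field of $T_1$, and fix a positive system $\Phi_1^+$. For $\alpha\in\Phi_1^+$ write $\alpha(\gamma_1)=f_\alpha^{m_\alpha}$ with $f_\alpha\in L_1^c$ and $m_\alpha\geq 1$ maximal. This is possible since $\alpha(\gamma_1)$ is transcendental. Let $L$ be obtained from $L_1$ by adjoining a root of unity, and large enough to contain the $f_\alpha$. Put $\Theta=\Gal(L/K)$ and $\ell=L\cap\overline\QQ$.

By Proposition \ref{prop_test}.(ii), the twisted root data of the couples $(H_2,T_2)$ fall into at most two $K$--isomorphism classes. We treat each class separately and fix a representative $(H_0,T)$ of it. The isomorphisms $(H_0,T)\to(H_2,T_2)$ which induce a given isomorphism of root data form a torsor under $T$ \cite[XXIV, prop.~2.11]{SGA3}. As $L$ splits $T$, the couple $(H_2,T_2)$ is the twist of $(H_0,T)$ by a cocycle
\[
\xi\in Z^1\bigl(\Theta,\,Y\otimes L^\times\bigr),\qquad Y=X_*(T).
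\]

\noindent\emph{The model.} Let $A\subset K$ be a smooth finitely generated $\ZZ$--algebra with fraction field $K$. Let $B$ be its integral closure in $L$, and put $B^c=B\cdot\ell^c\subset L^c$. After inverting an element of $A$, the following conditions hold. They do not involve the partner, and they persist if we invert more elements.

\smallskip
(i) The ring $B$ is factorial and \'etale over $A$. The couple $(H_0,T)$ extends to a semisimple $A$--group scheme with a maximal torus.

\smallskip
(ii) The elements $f_\alpha$ and $\alpha(\gamma_1)^2-1$ are units of $B$, and $B$ is flat over $\ZZ[f_\alpha]$.

\smallskip
(iii) For $(\alpha,\zeta)\in\Phi_1^+\times\mu$, the element $f_\alpha-\zeta$ of $B^c$ is a unit or is prime. Distinct couples give distinct prime ideals.

\smallskip
(iv) The valuation of each height one prime of $A$ is good.

\smallskip
\noindent For (i) we use that the class group of $B$ is finitely generated; so is the group $B^\times$ \cite[ch.~2, \S 7]{L}. Condition (ii) is generic flatness. It implies that $f_\alpha$ remains transcendental over $\mathbb F_p$ modulo any height one prime of residue characteristic $p>0$. For (iii) we apply Proposition \ref{prop_cyclo} of the appendix and invert the norms of the finitely many exceptional elements.

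For (iv), we arrange that $H_1$ extends to a semisimple $A$--group scheme $\mathcal H_1$, that $\Gamma_1\subset\mathcal H_1(A)$, and that $\Ad\Gamma_1$ spans $\End(\Lie\mathcal H_1)$. A reduction of $\Gamma_1$ is then Zariski-dense as soon as it is infinite, because the Lie algebra of its closure is a non-zero invariant subspace. In positive residue characteristic, the reduction of $\gamma_1$ has infinite order. In characteristic zero, Jordan's theorem gives an integer $n$ such that $n$--th powers commute in every finite subgroup. We choose $g,h\in\Gamma_1$ with $[g^n,h^n]\neq1$ and invert a non-zero entry of $\Ad[g^n,h^n]-1$.

\medskip
\noindent\emph{The residues.} Let $w$ be a height one prime of $B$, lying over $v$, with decomposition group $\Theta_w$. We call $w$ \emph{cyclotomic} if some $f_\alpha$ is a root of unity modulo $w$. Such a prime has residue characteristic zero. By (iii), $\alpha\in\Phi_1^+$ is then unique, so $\Theta_w$ stabilizes $\{\pm\alpha\}$. The primes of $B^c$ above $w$ are generated by the $f_\alpha-\zeta$, where $\zeta$ runs over the roots of a monic irreducible polynomial $p_w\in\ell[x]$. By (ii), $p_w(f_\alpha)$ lies in no height one prime of positive residue characteristic. Hence it generates $w$. We write $H_{2,\alpha}$ for the subgroup of type $A_1$ of $H_2$ attached to the roots proportional to $\alpha$.

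Applying the valuation $w$ to $\xi|_{\Theta_w}$ gives a class $\partial_w\xi\in H^1(\Theta_w,Y)$.

\begin{claim}\label{claim_res}
(a) If $\beta(\gamma_2)\not\equiv1$ modulo $w$ for all $\beta\in\Phi_2$, then $\partial_w\xi=0$. This is so whenever $w$ is not cyclotomic.

\smallskip
\noindent (b) Let $w$ be cyclotomic, attached to $\alpha$. Then $\partial_w\xi$ vanishes on the stabilizer of $\alpha$ in $\Theta_w$. If $H_{2,\alpha}$ is anisotropic over $K_v$, then $\partial_w\xi=0$.
\end{claim}

By (i), the apartment of $T$ in the building of $H_0$ contains a Galois-fixed hyperspecial point. Taking it as origin, we identify the hyperspecial points of the apartment with $Y$. Twisting by $\xi$ replaces the Galois action by $\sigma*y=\sigma y-w(\xi_\sigma)$. So a subgroup of $\Theta_w$ fixes a hyperspecial point of the apartment of $T_2$ if and only if $\partial_w\xi$ vanishes on it. If $\beta\in\Phi_2$ is proportional to $\alpha\in\Phi_1^+$, then $\beta(\gamma_2)$ and $f_\alpha$ have a common non-trivial power. Thus $\beta(\gamma_2)\equiv1$ forces $w$ to be cyclotomic and attached to $\alpha$. The Claim now follows from (iv) and Proposition \ref{prop_apart}.

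\smallskip
Since $B$ is factorial, $L^\times/B^\times$ is the permutation module on the height one primes. If all the $\partial_w\xi$ vanish, Shapiro's lemma shows that
\begin{equation}\tag{$*$}
[\xi]\ \text{ comes from the finite group }\ H^1(\Theta,Y\otimes B^\times).
\end{equation}
This is the finiteness mechanism used for tori in \cite{RR2}.

\medskip
\noindent\emph{Proof of (1).} Let $U\subset (L^c)^\times$ be generated by $U_0=\mu\cdot B^\times$ and by those $f_\alpha-\zeta$ which are prime. It contains the generators $p_w(f_\alpha)$ of all cyclotomic primes. By Claim \ref{claim_res}.(a) and Shapiro's lemma, we may assume that $\xi$ takes its values in $Y\otimes(U\cap L^\times)$.

Put $\Theta^c=\Gal(L^c/K^c)\subset\Theta$. An element of $\Theta^c$ fixes $\mu$ and sends $f_\alpha$ into $\mu\cdot f_{\alpha'}^{\pm1}$ for some $\alpha'\in\Phi_1^+$. As $f^{-1}-\zeta=-\zeta f^{-1}(f-\zeta^{-1})$, the group $U$ is stable under $\Theta^c$. By (iii), $U/U_0$ is the permutation module on the primes $(f_\alpha-\zeta)$.

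Suppose that $\sigma\in\Theta^c$ stabilizes such a prime. Then $\sigma\alpha=\pm\alpha$. If $\sigma\alpha=-\alpha$, both $\alpha(\gamma_1)$ and its inverse are congruent to $\zeta^{m_\alpha}$, contrary to (ii). So $\sigma\alpha=\alpha$. By Claim \ref{claim_res}.(b) and Shapiro's lemma, the image of $\xi$ in $H^1(\Theta^c,Y\otimes U/U_0)$ is zero. Hence the restriction of $[\xi]$ to $\Theta^c$ comes from $H^1(\Theta^c,Y\otimes U_0)$. This group is finite, because $U_0/\mu$ is finitely generated and $H^1(\Theta^c,Y\otimes\mu)\cong H^2(\Theta^c,Y)$. There are thus finitely many possibilities for $H_2\times_KK^c$.

\medskip
\noindent\emph{Proof of (2).} In view of Claim \ref{claim_res} and $(*)$, it is enough to establish the next statement and then to invert one more element of $A$.

\begin{claim}\label{claim_real}
There is a finite set of cyclotomic primes, independent of the partner, outside of which $H_{2,\alpha}$ is anisotropic over $K_v$.
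\end{claim}

Extend $\iota$ to $\iota:L\to\CC$, and let $c\in\Theta$ be induced by complex conjugation. Let $r$ be the real rank of $H_1$ at $\iota$. Since $\gamma_1$ is $\RR$--regular, the fixed space of $c$ in $V$ has dimension $r$, and the roots with $c\alpha=-\alpha$ are those of the anisotropic kernel. The image of $\Theta$ in $\mathrm{GL}(V)$ contains the Weyl group. By condition (R), after replacing $w$ by a conjugate we may assume that $c\alpha=-\alpha$. We fix such a root $\alpha$.

Let $d$ be the transcendence degree of $K$. The homomorphisms $z:B\to\CC$ form a complex manifold of dimension $d$. Those with $z\circ c=\bar z$ are the real points of a real structure on it. Let $\Omega$ be a connected open neighbourhood of $\iota$ in this real manifold, on which the differential of $f_\alpha$ does not vanish. Each $z\in\Omega$ maps $A$ to $\RR$, and the fibre of $\mathcal H_1$ at $z$ has real rank $r$, since real forms are locally constant in a family.

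As $c\alpha=-\alpha$, the function $f_\alpha$ has modulus $1$ on $\Omega$. It is a submersion of $\Omega$ onto an open subset of the unit circle. The conjugates over $\iota(\ell)$ of a root of unity become dense in the circle when its order grows. So, for all but finitely many $w$ attached to $\alpha$, the generator $p_w(f_\alpha)$ of $w$ vanishes on a real analytic submanifold $\Omega_w\subset\Omega$ of dimension $d-1$. The exceptions do not depend on the partner.

Let $w$ be non-exceptional. The manifolds $\Omega$ and $\Omega_w$ are totally real. Hence a non-zero element of $B$ has a nowhere dense zero set in $\Omega$, and an element of $B\setminus w$ has a nowhere dense zero set in $\Omega_w$. As $B$ is countable, Baire's theorem gives a point $z\in\Omega_w$ with kernel $w$, and a sequence $z_n\to z$ in $\Omega$ with every $z_n$ injective.

The group $H_{2,\alpha}$ is defined over the fixed field $K_\alpha$ of the stabilizer of $\{\pm\alpha\}$ in $\Theta$. It corresponds to a quaternion algebra $(a,b)$ over $K_\alpha$. Each $z_n$ embeds $K_\alpha$ in $\RR$. For this embedding $H_2$ has real rank $r$, by Lemma \ref{lem_bounded}.(2). The torus $T_2$ has real rank $r$ as well, because complex conjugation acts on $V$ by $c$. So the split part of $T_2$ is a maximal split torus. It is centralized by $H_{2,\alpha}$, which is therefore compact. This means that
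\[
z_n(a)<0\quad\text{and}\quad z_n(b)<0\quad\text{for all }n.
\]

The completion of $K_\alpha$ at $w$ is $K_v$. Suppose that $(a,b)$ splits over $K_v$. Then $as^2+bt^2=1$ has a solution in $K_v$. By approximation we find $s,t\in K_\alpha$ such that $q=as^2+bt^2$ lies in the local ring $B_w$ and is congruent to $1$. Then $z_n(q)\leq0$ for all $n$, whereas $z_n(q)$ tends to $z(q)=1$. This contradiction proves the Claim, and (2) with it.

\medskip
\noindent\emph{Proof of (3).} Here $\Phi_2$ meets $\Phi_1$. By Proposition \ref{prop_test}.(ii), there are finitely many possibilities for the subset $\Phi_2$ of $V$. Also $L$ contains finitely many roots of unity. So there is an integer $N\geq1$, independent of the partner, such that $\alpha(\gamma_1)^N$ is a power of $\beta(\gamma_2)$ whenever $\alpha\in\Phi_1$ and $\beta\in\Phi_2$ are proportional. We invert the norms of the elements $\alpha(\gamma_1)^N-1$. Claim \ref{claim_res}.(a) then applies to every $w$, and we conclude by $(*)$.
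\end{proof}

Two Riemannian manifolds are \emph{length-commensurable} if the rational multiples of the lengths of their closed geodesics form the same set.

\begin{corollary}\label{cor_hyp}
Let $\mathbf H$ be a real hyperbolic space of dimension $\geq5$, a complex hyperbolic space of complex dimension $\geq3$, a quaternionic hyperbolic space of quaternionic dimension $\geq2$, or the octonionic hyperbolic plane. Let $G$ be the corresponding adjoint real group. Let $(\Gamma_i)_{i\in I}$ be finitely generated, discrete, torsion-free and Zariski-dense subgroups of $G(\RR)$ such that the manifolds $\Gamma_i\backslash\mathbf H$ are pairwise length-commensurable. Then the hulls of the $\Gamma_i$ fall into finitely many isomorphism classes over their common trace field.
\end{corollary}

\begin{proof}
The closed geodesics of $\Gamma_i\backslash\mathbf H$ come from the non-trivial semisimple elements $\gamma\in\Gamma_i$. If $\gamma$ has translation length $l$, the product of its eigenvalues of modulus $>1$ is $\pm e^{\lambda l}$, where $\lambda>0$ depends only on $\mathbf H$. So the $\Gamma_i$ are pairwise weakly commensurable, as in \cite[\S 8]{PR2}. Since $G$ satisfies (R), Theorem \ref{main}.(2) applies.
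\end{proof}

\begin{remarks}\label{rem_final}
(a) The embedding in Theorem \ref{main}.(2) need not be the one with which $\Gamma_1$ is given. Let $G$ be any split simple adjoint $\QQ$--group. Let $\Gamma_1$ be generated by a tuple in $G(\CC)^n$, $n\geq2$, lying on no proper $\QQ$--subvariety. An automorphism of $\CC$ moves this tuple into a maximal compact subgroup. This gives a real embedding of $K$ at which $H_1$ is compact. So the conjecture holds for almost all $n$--generated subgroups of $G(\CC)$, and of each of its real forms.

\smallskip
\noindent (b) If no embedding satisfies (R), for instance if $H_1$ is split, we obtain finiteness over $K^c$ but not over $K$. By Claim \ref{claim_res}, the only obstruction left is formed by the residues at the cyclotomic primes, which have order at most $2$.

\smallskip
\noindent (c) The method does not give the finiteness of the set of forms having the same maximal tori as $H_1$. The residues are controlled through the bounded subgroup $\Gamma_2$, which has no substitute in that problem.
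\end{remarks}

\section{Appendix: roots of unity along divisors}

Let $\ell$ be a number field. We use two diophantine results.

The first is due to Dvornicich-Zannier \cite[cor.~1]{DZ}. Let $P\in\ell^c[x,y]$ be such that $P(x^m,y)$ is irreducible for all $m\geq1$. Then $P(\zeta,y)$ is irreducible in $\ell^c[y]$ for all but finitely many $\zeta\in\mu$.

The second is due to Ihara, Serre and Tate \cite[ch.~8, \S 6]{L}. In characteristic zero, a geometrically irreducible curve in $\mathbb G_m^2$ with infinitely many torsion points is a translate of a subtorus by a torsion point.

\begin{proposition}\label{prop_cyclo}
Let $D$ be a normal, geometrically integral $\ell^c$--algebra of finite type, with fraction field $M$. Let $f_1,\dots,f_n\in D^\times$ be non-constant and pairwise multiplicatively independent. Assume that no $f_i$ is a $p$--th power in $M$ for a prime $p$. Then, for all but finitely many couples $(i,\zeta)$ with $\zeta\in\mu$:

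\smallskip
(i) the element $f_i-\zeta$ is prime in $D$;

\smallskip
(ii) it divides no $f_j-\zeta'$ with $\zeta'\in\mu$ and $(j,\zeta')\neq(i,\zeta)$.
\end{proposition}

\begin{proof}
(i) Put $f=f_i$. Let $M_0$ be the algebraic closure of $\ell^c(f)$ in $M$. Write $M_0=\ell^c(f,g)$, where $g$ has minimal polynomial $P(f,y)$ with $P\in\ell^c[x,y]$ monic in $y$. Since $D$ is normal, $g\in D$. By Kummer theory $x^m-f$ is irreducible over $M_0$ for every $m$. So $M_0$ and $\ell^c(f^{1/m})$ are linearly disjoint over $\ell^c(f)$, and $P(x^m,y)$ is irreducible.

Let $C$ be the curve $P=0$. By the theorem of Dvornicich-Zannier, the subscheme $x=\zeta$ of $C$ is the spectrum of a field for almost all $\zeta$. The morphism $(f,g):\Spec D\to C$ has a geometrically integral generic fibre, since $M_0$ is algebraically closed in $M$. So almost all its closed fibres are integral. It follows that $D/(f-\zeta)$ is a domain for almost all $\zeta$.

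\smallskip
\noindent (ii) A common prime divisor of $f_i-\zeta$ and $f_j-\zeta'$ can occur only for $i\neq j$. It is mapped to a torsion point by $(f_i,f_j):\Spec D\to\mathbb G_m^2$. If this morphism is dominant, only finitely many prime divisors are mapped to points. Otherwise the closure of its image is a geometrically irreducible curve. By multiplicative independence this curve is not a torsion translate of a subtorus, so it has finitely many torsion points. In both cases only finitely many $\zeta$ occur.
\end{proof}

\end{document}
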